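\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}_p}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\HT}{\mathcal{F}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Sp}{Sp}

\title[Cyclotomic towers over non-abelian fields]{Mordell--Weil groups in cyclotomic towers over non-abelian fields; the non-ordinary case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $p$-adic logarithms of the points which an abelian variety acquires high in a cyclotomic tower satisfy quadratic relations, governed by the inertia group at $p$. We combine these relations with a transcendence theorem of Waldschmidt. This gives Mazur's finite generation conjecture for abelian varieties over $\Q$ with large monodromy at $p$, after base change to Galois $p$-extensions or to $S_m$-fields of even degree $m$, provided that the dimension is large compared with the degree. No automorphy, vanishing of a $\mu$-invariant or finiteness of a Tate--Shafarevich group is assumed.
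\end{abstract}

\maketitle

\section{Introduction}

Non-commutative Iwasawa theory \cite{CFKSV} presupposes some control of the arithmetic of an abelian variety $A$ over the cyclotomic $\Z_p$-extension $F_\infty$ of a non-abelian number field $F$. The most basic expectation is Mazur's conjecture \cite{Mazur} that $A(F_\infty)$ is finitely generated. Kato \cite{Kato} and Rohrlich \cite{Rohrlich} proved it for modular $A$ and abelian $F$.

Beyond abelian fields the usual tool is a congruence between a field and a $p$-extension of it. Hachimori and Matsuno \cite{HM} use such congruences for Selmer groups, and Bouganis \cite{Bouganis} proves them for $L$-values of CM elliptic curves, with extensions of Heisenberg type in view. To bound ranks in this way one needs $\mu=0$ over the smaller field. For an elliptic curve over $\Q$ this is now known for large $p$ \cite{GZ}, but the proof uses modularity. At non-ordinary primes, results such as \cite{IK,LP,FM} assume that a signed Selmer group is cotorsion, or that an algebraic $p$-adic $L$-function is non-zero.

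Here we prove cases of the conjecture over non-abelian fields in which the only hypotheses on $A$ concern its dimension and its behaviour at $p$.

Let $p$ be an odd prime, and fix an embedding $\bar\Q\subset\C$. We write $\Q_n$ for the subfield of degree $p^{n-1}$ of $\Q(\mu_{p^n})$. For a number field $F$ we put $F_n=F\Q_n$ and $F_\infty=\bigcup F_n$, and we write $d_F$ for its discriminant. Let $A$ be a polarized abelian variety over $\Q$ of dimension $g$. Let $\g\subset\operatorname{End}(V_pA)$ be the Lie algebra of the image of the inertia group at $p$. We say that $A$ has \emph{large monodromy at $p$} if $\g\supset\mathfrak{sp}(V_pA)$.

\begin{theorem}\label{main}
Suppose that $A$ has large monodromy at $p$, and that one of the following holds.
\begin{enumerate}
\item $F/\Q$ is Galois, its group is a $p$-group, and $d(d-1)<g$ for the degree $d$ of each irreducible character of this group.
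\item $F$ has even degree $m$, the Galois group of $\Q$ is doubly transitive on the embeddings of $F$, and $(m-1)(m-2)<g$.
\item $F$ is as in (2), except that $m\ge3$ is odd and the prime-to-$p$ part of $(-1)^{(m-1)/2}\,m\,d_F$ is not a square modulo $p$.
\end{enumerate}
Then $A(F_\infty)$ is finitely generated.
\end{theorem}

The first two cases come from a statement about a single Artin twist.

\begin{theorem}\label{artin}
Suppose that $A$ has large monodromy at $p$. Let $\rho$ be an irreducible Artin representation of $\Gal(\bar\Q/\Q)$, with character field $\Q(\rho)$. Assume that
\begin{enumerate}
\item the degree $d$ of $\rho$ is odd and $d(d-1)<g$,
\item no prime above $p$ splits in $\Q(\rho,\mu_p)$ over its maximal real subfield.
\end{enumerate}
Then $\rho\otimes\chi$ occurs in $A(\bar\Q)\otimes\bar\Q$ for only finitely many characters $\chi$ of $\Gal(\Q_\infty/\Q)$.
\end{theorem}

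Both theorems rest on relations that hold for all $A$ and all $F$. The Hodge--Tate filtration identifies $\Lie(A)\otimes\C$ with a Lagrangian subspace of $V_pA\otimes\C$ for the Weil pairing. So each $u\in\g\otimes\C$ defines a bilinear form $\beta_u(a,b)=\langle ua,b\rangle$ on $\Lie(A)\otimes\C$.

\begin{theorem}\label{relations}
For every $A$ and every number field $F$ there is an $n_0$ with the following property. If $n\ge n_0$ and $P,Q\in A(F_n)$ have trace zero to $F_{n-1}$, then
\[
\sum_{\sigma:F_n\to\C}\beta_u(\log\sigma P,\log\sigma Q)=0\qquad\text{for all }u\in\g\otimes\C .
\]
\end{theorem}

\textbf{Remarks:}
\begin{enumerate}
\item Large monodromy occurs in arbitrarily large dimension, as we show in the Appendix. For example, take $p=3$. The Jacobian of $y^2=f(x)$ has large monodromy for a set of density one of the monic $f\in\Z[x]$ with $f\equiv x^{17}+1\bmod 3$. Theorem \ref{main} applies to these Jacobians over every quartic field with group $A_4$ or $S_4$, and over every Heisenberg extension of degree $27$.

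\item Nothing is assumed about the rank of $A(F)$. In cases (1) and (2) the prime $p$ may split or ramify in $F$ in any way.

\item We fall short of the full conjecture. The forms $\beta_u$ vanish if $A$ is ordinary at $p$ or has complex multiplication, and then we obtain nothing. For a given $A$ we reach only representations of bounded degree. We do not bound the corank of the Tate--Shafarevich group.
\end{enumerate}

\textbf{On the strategy of the proof:} Let $\chi$ be a highly ramified character. We identify the local cohomology of $V_pA\otimes\chi$ with $V_pA\otimes\C$, in such a way that the local points become the Hodge--Tate filtration. The global classes then have coordinates which are values of overconvergent functions. Such values are linearly disjoint from the Hodge--Tate periods. Hence the inertia group can move the filtration without changing the dimension of its intersection with the global classes. Differentiating this fact gives Theorem \ref{relations}.

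After base change to $F$, the algebra $\g$ acts in the same way at all the embeddings of $F$. So the relations do not force any logarithm to vanish. For a twist of degree $d$ they show that the logarithms of $2d$ independent points span at most $d$ dimensions. A parity argument lowers this to $d-1$, which is less than transcendence theory allows.

The operator of Section 3 is modelled on Colmez's change of variable operators \cite[\S V.1]{Colmez}. Berger's differential equation has been used in Iwasawa theory by Berger \cite{Berger2}, Nakamura \cite{Nakamura} and Rodrigues Jacinto \cite{RJ}; the last of these also works near the boundary of weight space. The estimate in Lemma \ref{estimate}(2) is Dwork's method of enlarging a radius of convergence by Frobenius.

\section{The differential equation attached to an abelian variety}

In Sections 2--5, $V$ is the rational Tate module of an arbitrary abelian variety over $\Q_p$, with Lie algebra $\mathfrak t$, and $\g$ is the Lie algebra of the image of inertia. We fix compatible primitive $p^n$-th roots of unity $\zeta_n$, put $K_n=\Q_p(\zeta_n)$, and let $\sigma_a$ raise them to the power $a\in\Z_p^\times$. The valuation $v$ on $\C$ satisfies $v(p)=1$.

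\textbf{The Hodge--Tate sequence:} Write $D_{dR}=D_{dR}(V)$, so that $D_{dR}/\Fil^0=\mathfrak t$. We have $B_{dR}^+\otimes V=B_{dR}^+\otimes\Fil^0+\,tB_{dR}^+\otimes D_{dR}$. Reduction modulo $t$ gives
\[
0\to\C\otimes\mathfrak t\xrightarrow{\ j\ }\C\otimes V\xrightarrow{\ \pr\ }\C\otimes\Fil^0\to0,
\]
where $j$ is induced by multiplication by $t$. We write $\HT$ for the image of $j$.

\textbf{Overconvergence:} Let $\mathbf A\subset W(\C^\flat)$ be the ring of sums $\sum_{i\ge0}p^i[b_i]$ with $v^\flat(b_i)\ge-c(i+1)$ for some $c$, and put $\mathbf B=\mathbf A[1/p]$. For $b\in\mathbf B$ the value $\theta_n(b)=\theta(\varphi^{-n}b)\in\C$ is defined for all large $n$.

Let $R_s$ be the ring of analytic functions over $\Q_p$ on $s\le|X|<1$, and let $|\cdot|_s$ be the Gauss norm of radius $s$. We put $Y=1+X$ and $t=\log Y$, so that $\varphi(Y)=Y^p$ and $\sigma_a(Y)=Y^a$. By \cite{CC1}, the module $D^\dagger=D^\dagger(V)\subset\mathbf B\otimes V$ has a basis $e$, over the bounded functions in $\bigcup R_s$, in which the matrix $\Pi$ of $\varphi$ and its inverse have integral Laurent coefficients. Let $D$ be the span of $e$ over $\bigcup R_s$, and let $\psi$ be the usual left inverse of $\varphi$.

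\textbf{Berger's module:} We recall the following from \cite[\S\S4.1, 5.4]{Berger}. Fix $s_0\ge1/p$ close enough to $1$, and let $D_0$ be the $R_{s_0}$-span of $e$. Put $\nabla=\lim_{a\to1}(\sigma_a-1)/\log a$. There is a free $R_{s_0}$-module $N_0$, with $D_0\subset N_0\subset t^{-1}D_0$, which is stable under $\psi$, the $\sigma_a$ and $\partial=t^{-1}\nabla$. It generates a $(\varphi,\Gamma)$-module $N$. On functions $\partial$ is $Y\,d/dY$, and
\[
\partial\varphi=p\varphi\partial,\qquad\partial\sigma_a=a\sigma_a\partial .
\]
If $|\zeta_n-1|\ge s_0$, the fibre of $N_0$ at $Y=\zeta_n$ is $K_n\otimes D_{dR}$. The evaluation $x\mapsto x(\zeta_n)$ commutes with $\sigma_a$, and
\[
(\varphi x)(\zeta_{n+1})=x(\zeta_n),\qquad(\psi x)(\zeta_n)=p^{-1}\Tr_{K_{n+1}/K_n}x(\zeta_{n+1}).
\]
An element $x\in N_0$ lies in $D_0$ if and only if all its values $x(\zeta_n)$ lie in $K_n\otimes\Fil^0$. For $x\in D_0$ let $\theta_n(x)\in\C\otimes V$ be the reduction of $\varphi^{-n}x\in B_{dR}^+\otimes V$. On $D^\dagger$ this agrees with the map $\theta_n$ above. For $x\in D_0$ and $y\in N_0$ we have
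\begin{equation}\label{theta}
\pr\theta_n(x)=x(\zeta_n),\qquad\theta_n(ty)=p^{-n}j(y(\zeta_n)).
\end{equation}
Since $\psi$ enlarges annuli of convergence, $N^{\psi=1}\subset N_0$ and $D^{\psi=1}\subset D_0$.

\textbf{Two norms:} Let $x\in N_0$ and $s_0\le s<1$. We write $|x|_s$ for the largest Gauss norm of the coordinates of $x$ in the basis $e$. Let $i\ge0$ be the integer with $s_0\le s^{p^i}<s_0^{1/p}$. We define $\|x\|_s$ in the same way, using the basis $\varphi^i(e)$.

\begin{lemma}\label{estimate}
There are $c>0$ and an integer $w\ge2$ such that, for all $x$, $s$ and $k\ge0$,
\begin{enumerate}
\item $c^{-1}|x|_s\le\|x\|_s\le c|x|_s$,
\item $\|\binom\partial kx\|_s\le s^{-(w-1)k}\|x\|_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Integrality and the log-convexity of Gauss norms give $|\Pi^{\pm1}|_s\le s^{-\kappa}$ for some $\kappa>0$. The two bases differ by $\Pi\varphi(\Pi)\cdots\varphi^{i-1}(\Pi)$. At radius $s$ this matrix and its inverse have norm at most $\prod_{l<i}s^{-\kappa p^l}\le s_0^{-\kappa}$. This proves (1).

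For (2), consider the Taylor series $\mathcal T(x)=\sum_k\binom\partial k(x)Z^k$. For a function $f$ we have $\mathcal T(fx)=\mathcal T(f)\mathcal T(x)$, and $\mathcal T(f)$ has norm at most $|f|_s$ when $|Z|\le s$. So it is enough to bound $\mathcal T$ on the vectors of $\varphi^i(e)$.

The operator $\partial$ is bounded for the norms $|\cdot|_s$, uniformly for $s_0\le s\le s_0^{1/p}$. Hence $|\binom\partial ke|_s\le\delta^{-k}$ in this range, for some $\delta>0$. The relation $\partial\varphi=p\varphi\partial$ gives
\[
\mathcal T(\varphi^ie)=\sum_k\varphi^i\Big(\binom\partial ke\Big)\big((1+Z)^{p^i}-1\big)^k .
\]
On $|Z|=s^{w-1}$ the Gauss norm of $(1+Z)^{p^i}-1$ is at most $\max_{l\ge0}p^{-l}s_0^{(w-1)/p^{l+1}}$. For $w$ large this is at most $\delta$, independently of $s$. Then $\mathcal T(\varphi^ie)$ has norm at most $1$.
\end{proof}

\textbf{Differential operators of infinite order:} Let $\m=(p,X)\subset\Z_p[[X]]$. Elements of $\m^k$ have norm at most $s^k$, and $Y^z-1\in\m^{v(z)+1}$ for $z\in\Z_p$. Let $\mathcal S$ be the set of functions of $b\in\Z_p$ of the form
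\[
f(b)=\sum_{k\ge0}f_k\binom bk,\qquad f_k\in\m^{wk}.
\]
It is a ring, closed under coefficientwise limits. By Lemma \ref{estimate}, each $f\in\mathcal S$ defines a continuous operator $f(\partial)=\sum f_k\binom\partial k$ on $N_0$, and $\|f(\partial)x\|_s\le\|x\|_s$.

\begin{lemma}\label{taylor}
There is an $r\ge2w$ such that $\sigma_a=f_a(\partial)$ on $N_0$ for all $a\in1+p^r\Z_p$, where $f_a(b)=Y^{(a-1)b}$.
\end{lemma}

\begin{proof}
We have $f_a(b)=\sum_k(Y^{a-1}-1)^k\binom bk$, so $f_a\in\mathcal S$. On the sections over a fixed closed annulus, $t$ and $\partial$ are bounded operators with $[\partial,t]=1$. For $a$ close to $1$ we therefore have on that annulus
\[
\sigma_a=a^{t\partial}=\sum_k\frac{((a-1)t)^k}{k!}\partial^k=\sum_k(Y^{a-1}-1)^k\binom\partial k .
\]
For $x\in N_0$, both $\sigma_ax$ and $f_a(\partial)x$ are analytic on $s_0\le|X|<1$. So they agree everywhere.
\end{proof}

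\section{A twisted Mellin transform}

Let $\chi_n(a)=\zeta_n^{\log a}$. This is a character of $\Z_p^\times$ of conductor $p^n$, and it is a faithful character of $\Gal(\Q_n/\Q)$. For a character $\chi$ modulo $p^n$ and $y\in K_n$ we put
\[
[y]_\chi=\sum_{a\in(\Z/p^n)^\times}\chi(a)^{-1}\sigma_a(y).
\]
We use the same notation for vectors with coordinates in $K_n$. Our aim is to interpolate the sums $[x(\zeta_n)]_{\chi_n}$, divided by the Gauss sums $G_n=[\zeta_n]_{\chi_n}\ne0$, by a single element of $N$.

Put $\lambda(b)=p^{-r}\log(1+p^rb)$ and $h(b)=Y^{\lambda(b)-b}$. We have $\lambda(b)-b=\sum_{i\ge2}c_ib^i$, where $v(c_i)=(i-1)r-v(i)$. Thus $v(c_i)\ge r$ and $v(c_i)+1\ge iw$. The expansion
\[
Y^{c_ib^i}=\sum_k(Y^{c_i}-1)^k\binom{b^i}k
\]
shows that each factor $Y^{c_ib^i}$ of $h$ lies in $\mathcal S$. Hence $h\in\mathcal S$, and we set $\mu=h(\partial)$.

\begin{lemma}\label{mu}
\begin{enumerate}
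\item If $a=1+p^rz$ with $z\in\Z_p$, then $\mu(Y^z\sigma_ax)=Y^{\lambda(z)}\mu(x)$.
\item The operator $\mu$ preserves $D_0$ and $D_0\cap D^\dagger$.
\item Let $n$ be large and $U=(1+p^r\Z_p)/(1+p^n\Z_p)$. For all $x\in N_0$,
\[
\sum_{a\in U}\chi_n(a)^{-1}\zeta_n^a\,\sigma_a(x(\zeta_{n-r}))=G_n\cdot(\mu x)(\zeta_{n-r}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\binom\partial kY^z\sigma_a=Y^z\sigma_a\binom{a\partial+z}k$. Now substitute Lemma \ref{taylor} for $\sigma_a$. The resulting double series converges absolutely, since $\binom bi\binom{ab+z}k$ is integer-valued of degree $i+k$. We find $\mu Y^z\sigma_a=f(\partial)$, where
\[
f(b)=Y^{z+(a-1)b}h(ab+z)=Y^{\lambda(ab+z)-b}.
\]
As $1+p^r(ab+z)=a(1+p^rb)$, this is $Y^{\lambda(z)}h(b)$.

(2) Let $\zeta=\zeta_i$. For fixed $x$, the value $(f(\partial)x)(\zeta)$ depends linearly on the function $b\mapsto f(b)(\zeta)$. The function $\zeta^{\lambda(b)-b}$ has period $p^{\max(i-r,0)}$. So it is a linear combination of the characters $b\mapsto\zeta^{(a-1)b}$ with $a\in1+p^r\Z_p$. By Lemma \ref{taylor}, $(\mu x)(\zeta)$ is the same combination of the $\sigma_a(x(\zeta))$. Hence $\mu$ preserves the conditions that define $D_0$. It also preserves boundedness of the coordinates, since $|\mu x|_s\le c^2|x|_s$.

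(3) Let $n\ge2r$. Then $\chi_n(1+p^{n-r}y)=\zeta_r^y$. Summing over this subgroup shows that only the $a\in U$ contribute to $G_n$. With $\zeta=\zeta_{n-r}$ we obtain
\[
\sum_{a\in U}\chi_n(a)^{-1}\zeta_n^a\,\zeta^{(a-1)b}=\zeta^{-b}\chi_n(1+p^rb)\,G_n=G_n\,\zeta^{\lambda(b)-b}.
\]
This makes the linear combination in (2) explicit, and proves the formula.
\end{proof}

For $x\in N_0$ we put $\xi_1(x)=\varphi^r\mu\psi^r(Y^{-1}x)$. If $a=1+p^rz$, then $\psi^r(Y^{-1}\sigma_ax)=Y^z\sigma_a\psi^r(Y^{-1}x)$. So Lemma \ref{mu}(1) gives $\xi_1(\sigma_ax)=Y^{\log a}\xi_1(x)$. We may therefore define
\[
\xi(x)=\sum_{a\in\Z_p^\times/(1+p^r\Z_p)}Y^{-\log a}\,\xi_1(\sigma_ax).
\]
This is a continuous map from $N_0$ to the sections of $N$ over a fixed smaller annulus.

\begin{proposition}[Interpolation properties]\label{xi}
\begin{enumerate}
\item We have $\xi(\sigma_ax)=Y^{\log a}\xi(x)$ for all $a\in\Z_p^\times$, and $\xi(\nabla x)=t\,\xi(x)$.
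\item We have $\xi(D_0)\subset D$ and $\xi(D_0\cap D^\dagger)\subset D^\dagger$.
\item For $n$ large, $G_n\cdot(\xi x)(\zeta_n)=[x(\zeta_n)]_{\chi_n}$ for all $x\in N_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first formula in (1) follows from the definition, and the second is its derivative at $a=1$. Part (2) follows from Lemma \ref{mu}(2).

For (3), write $x=\sum_{0\le i<p^r}Y^i\varphi^r(x_i)$, where $x_i=\psi^r(Y^{-i}x)$. Then $x(\zeta_n)=\sum_i\zeta_n^ix_i(\zeta_{n-r})$. The subgroup $1+p^{n-r}\Z_p$ fixes each $x_i(\zeta_{n-r})$. Summing over it, we see that only $i=1$ contributes to $\sum_{a\in U}\chi_n(a)^{-1}\sigma_a(x(\zeta_n))$. By Lemma \ref{mu}(3) this sum equals $G_n\cdot\xi_1(x)(\zeta_n)$. It remains to sum over the cosets of $U$.
\end{proof}

\section{The Bloch--Kato and Hodge--Tate sequences}

We use three known facts about Iwasawa cohomology.

\begin{enumerate}
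\item[(a)] The space $D/(\psi-1)D$ is finite dimensional. There are equivariant maps $\cl_n:D^{\psi=1}\to H^1(K_n,V)$ and exact sequences
\[
0\to D^{\psi=1}/(\sigma_{1+p^n}-1)\to H^1(K_n,V)\to D/(\psi-1)D .
\]
See \cite[\S\S3.3, 4.3, 4.4]{KPX}. The same holds for $D^\dagger$ \cite{CC2}.

\item[(b)] The module $(D^\dagger)^{\psi=1}$ is the Iwasawa cohomology of $V$, and $\cl_n$ is the projection to level $n$. For $x$ in this module and $n$ large, $\exp^*\cl_n(x)=p^{-n}x(\zeta_n)$ \cite[II.1.3, III.3.2, IV.2.1]{CC2}.

\item[(c)] If $y\in N^{\psi=1}$, then $\nabla y\in D^{\psi=1}$. For $n$ large, $\cl_n(\nabla y)$ equals $\exp(y(\zeta_n))$ up to a non-zero factor independent of $y$ \cite[Theorem 3.10]{Nakamura}.
\end{enumerate}

For a $\Q_p[\Z_p^\times]$-module $M$ we write $M_\chi=M\otimes_\chi\C$. The sum $[\,\cdot\,]_\chi$ identifies $(K_n)_\chi$ with $\C$. So the maps of Bloch and Kato \cite{BK} give an exact sequence
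\[
0\to\C\otimes\mathfrak t\xrightarrow{\ \exp\ }H^1(K_n,V)_\chi\xrightarrow{\ \exp^*\ }\C\otimes\Fil^0\to0 .
\]
The Kummer class of a point $P$ defined over $K_n$ has image $\exp([\log P]_\chi)$.

\begin{proposition}\label{comparison}
For $n$ large there is an isomorphism $\Xi_n:H^1(K_n,V)_{\chi_n}\to\C\otimes V$ such that
\[
\Xi_n(\cl_nx)=\theta_n(\xi x)\qquad(x\in D^{\psi=1}).
\]
Moreover $\pr\circ\,\Xi_n$ is a non-zero multiple of $\exp^*$, and $\Xi_n\circ\exp$ is a non-zero multiple of $j$.
\end{proposition}

\begin{proof}
By (a), for $n$ large $\cl_n$ identifies $(D^{\psi=1})_{\chi_n}$ with $H^1(K_n,V)_{\chi_n}$, and this space is spanned by the image of $(D^\dagger)^{\psi=1}$. By Proposition \ref{xi}(1), $\theta_n\circ\xi$ factors through it. This defines $\Xi_n$. The statement on $\exp^*$ follows from \eqref{theta}, Proposition \ref{xi}(3) and (b).

For $y\in N^{\psi=1}$ we have
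\[
\Xi_n(\cl_n\nabla y)=\theta_n(t\,\xi y)=p^{-n}G_n^{-1}\,j([y(\zeta_n)]_{\chi_n}).
\]
By (c), the statement on $\exp$ follows once the vectors $[y(\zeta_n)]_{\chi_n}$ are known to span $\C\otimes\mathfrak t$.

Let $l\in K_n\otimes D_{dR}$ have trace zero to $K_{n-1}$. By interpolation on the annulus, choose $y_0\in N_0$ with $y_0(\zeta_i)=l$ for $i\ge n$ and $y_0(\zeta_i)=0$ for $i<n$. Put $\Sigma=\sum_{0\le i<p}\sigma_{1+p^{n-1}}^i$. Both $(\psi-1)y_0$ and $\Sigma y_0$ vanish at every $\zeta_i$, so they lie in $D_0$. Thus $\Sigma$ kills the class of $(\psi-1)y_0$ in $D/(\psi-1)D$. For $n$ large $\Sigma$ is invertible on this finite dimensional space, so the class is zero.

Hence there is a $y\in N^{\psi=1}$ with $y-y_0\in D$. Then $y(\zeta_i)\equiv l$ modulo $\Fil^0$ for large $i$. Taking traces, the same holds for $i=n$. Such elements $l$ give all of $\C\otimes\mathfrak t$, as required. Finally, $\Xi_n$ is an isomorphism by the five lemma.
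\end{proof}

\section{Constant and overconvergent periods}

Let $\breve\Q_p=W(\bar{\mathbb F}_p)[1/p]$. It is a subfield of both $\C$ and $\mathbf B$, and $\theta_n$ induces an automorphism of it.

\begin{lemma}\label{disjoint}
Let $\mathcal U\subset\C$ and $\mathcal B\subset\mathbf B$ be finite dimensional $\breve\Q_p$-subspaces. For $n$ large, the product map $\mathcal U\otimes_{\breve\Q_p}\theta_n(\mathcal B)\to\C$ is injective.
\end{lemma}

\begin{proof}
Elements of $\C$ whose valuations are distinct modulo $\Z$ are linearly independent over $\breve\Q_p$. Take a maximal such family $(u_i)$ in $\mathcal U$. Since $\breve\Q_p$ is complete and has the same residue field as $\C$, successive approximation shows that it is a basis.

The reduction of the lattice $\mathcal B\cap\mathbf A$ is a finite dimensional $\bar{\mathbb F}_p$-subspace of $\C^\flat$. So this lattice has a basis $(b_k)$ whose reductions have distinct valuations. The growth condition that defines $\mathbf A$ gives $v(\theta_nb_k)=p^{-n}v^\flat(\bar b_k)$ for large $n$. Hence, for large $n$, the products $u_i\theta_n(b_k)$ have valuations that are distinct modulo $\Z$.
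\end{proof}

\begin{proposition}\label{derivative}
Let $z_1,\dots,z_k\in\mathbf B\otimes V$, and let $L_n\subset\C\otimes V$ be the span of the $\theta_n(z_i)$. For $n$ large,
\[
u(L_n\cap\HT)\subset L_n+\HT\qquad\text{for all }u\in\g\otimes\C .
\]
\end{proposition}

\begin{proof}
Choose a $\Q_p$-basis of $V$. Let $Z$ be the matrix with columns $z_i$, and view $\pr$ as a matrix over $\C$. Let $\mathcal U$ and $\mathcal B$ be spanned by the minors of $\pr$ and of $Z$ respectively. By the Cauchy--Binet formula, each minor of $\pr\cdot\theta_n(Z)$ is the image of an element of $\mathcal U\otimes\theta_n(\mathcal B)$.

If the minor vanishes, so does that element, by Lemma \ref{disjoint}. An element $\tau$ of the inertia group fixes $\breve\Q_p$, so we may apply it to the first factor alone. Thus the corresponding minor of $\tau(\pr)\cdot\theta_n(Z)$ vanishes too.

The subspace $\HT$ is stable under the diagonal Galois action. So the kernel of $\tau(\pr)$ is $\tau_V^{-1}\HT$, where $\tau_V$ is the $\C$-linear action of $\tau$ through $V$. We conclude that
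\[
\operatorname{rank}\big(\pr\cdot\tau_V\cdot\theta_n(Z)\big)\le\operatorname{rank}\big(\pr\cdot\theta_n(Z)\big).
\]
For $u\in\g$ we may take $\tau_V=\exp(\varepsilon u)$, for all small $\varepsilon\in\Z_p$. If a family of matrices $M(\varepsilon)$ has maximal rank at $\varepsilon=0$, then $M'(0)$ maps the kernel of $M(0)$ into the image of $M(0)$. This is the assertion for $u\in\g$, and the general case follows by linearity.
\end{proof}

\section{The relative setting: quadratic relations}

\begin{proof}[Proof of Theorem \ref{relations}]
Let $A'=\operatorname{Res}_{F/\Q}A$, with the product polarization, and put $V=V_pA'$. Over $\bar\Q$ the variety $A'$ is a product of copies of $A$, indexed by the embeddings of $F$. Its inertial Lie algebra is $\g$, acting diagonally. The form $\beta'_u$ on $\Lie(A')\otimes\C$ is the sum of the forms $\beta_u$ on the factors.

Let $H_n$ be the first Galois cohomology group of $V$ over $\Q(\zeta_n)$, with ramification allowed at $p$ and at the bad primes. Let $\mathbf H^1$ and $\mathbf H^2$ be the corresponding Iwasawa cohomology modules, which are finitely generated. The cokernel of $\mathbf H^1\to H_n$ embeds in the part of $\mathbf H^2$ fixed by $\sigma_{1+p^n}$. This part is independent of $n$ for $n$ large. Hence a fixed finite set of generators of $\mathbf H^1$ spans $(H_n)_{\chi_n}$ for $n$ large.

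Let $x_1,\dots,x_k\in(D^\dagger)^{\psi=1}$ be the localizations of these generators. By Proposition \ref{xi}(2), the elements $z_i=\xi(x_i)$ lie in $\mathbf B\otimes V$. The space $L_n$ of Proposition \ref{derivative} is then the image of $(H_n)_{\chi_n}$ under localization followed by $\Xi_n$.

Let $P,Q\in A'(\Q_n)$, and write $\chi=\chi_n$. The Kummer class of $P$ is global, so Proposition \ref{comparison} gives
\[
j([\log P]_\chi)\in L_n\cap\HT .
\]
The Kummer class of $Q$, with coefficients in $V$, is locally trivial away from $p$. Global reciprocity therefore gives $\Tr_{K_n/\Q_p}(\exp^*z,\log Q)=0$ for all $z\in H_n$. Here the pairing between $\Fil^0$ and $\mathfrak t$ is the one induced by the Weil pairing. Applying this to all the conjugates of $Q$, we obtain
\[
([\exp^*z]_\chi,[\log Q]_{\chi^{-1}})=0 .
\]
By Proposition \ref{comparison}, the vector $j([\log Q]_{\chi^{-1}})$ is orthogonal to $L_n$. It is also orthogonal to the Lagrangian $\HT$. Now Proposition \ref{derivative} gives
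\begin{equation}\label{onechar}
\beta'_u([\log P]_\chi,[\log Q]_{\chi^{-1}})=0\qquad(u\in\g\otimes\C).
\end{equation}

The space of forms $\beta'_u$ is stable under $\Gal(\bar\Q_p/\Q_p)$, since this group normalizes $\g$. The same group permutes the faithful characters of $\Gal(\Q_n/\Q)$ transitively. So \eqref{onechar} holds for all of them. If $P$ has trace zero to $\Q_{n-1}$, it holds trivially for the other characters. Summing over all characters, we obtain the relation of the theorem with the algebra $F\otimes\Q_n$ in place of $F_n$.

Finally, $F_n$ is a direct factor of $F\otimes\Q_n$, stable under $\Gal(\Q_n/\Q_{n-1})$ for $n$ large. We extend the given points by zero on the other factors.
\end{proof}

Suppose now that $A$ has large monodromy. The Lie algebra $\mathfrak{sp}$ induces every symmetric form on a Lagrangian. So for each invariant differential $\omega$ over $\C$ we may take $\beta_u=\omega\otimes\omega$, and the relation becomes
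\begin{equation}\label{trace}
\sum_{\sigma:F_n\to\C}\log_\omega(\sigma P)\,\log_\omega(\sigma Q)=0 .
\end{equation}
We also note that $\operatorname{End}_{\bar\Q}(A)=\Z$, since every endomorphism commutes with $\g$.

\section{Using transcendence theory}

We need the following $p$-adic case of Waldschmidt's algebraic subgroup theorem \cite[Theorem 4.1]{W1}; see also \cite{W2}.

\begin{theorem}[Waldschmidt]\label{wald}
Let $B$ be an abelian variety over $\bar\Q$, and let $\Delta\subset B(\bar\Q)$ be a finitely generated subgroup. Suppose that $\log\Delta$ lies in a subspace of $\Lie(B)\otimes\C$ of dimension $\nu<\dim B$. Then there is an abelian subvariety $B'\ne B$ such that
\[
\frac{\operatorname{rank}(\Delta/\Delta\cap B')}{\dim(B/B')}\le\frac{2\nu}{\dim B-\nu}.
\]
\end{theorem}

\begin{lemma}\label{coefficients}
Assume that $\operatorname{End}_{\bar\Q}(A)=\Z$. Let $L$ be a number field, and let $\mathcal Y\subset A(\bar\Q)\otimes L$ be an $L$-subspace of dimension $2d$, where $d(d-1)<g$. Then for some embedding $\iota:L\to\C$ the image of $\mathcal Y$ under $\log\otimes\,\iota$ spans at least $d$ dimensions.
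\end{lemma}

\begin{proof}
Let $B=A\otimes\mathcal O_L$, and let $\Delta$ be a lattice in $\mathcal Y$. The abelian subvarieties of $B$ correspond to the $\Q$-subspaces $U\subset L$.

Choose $2d$ rational linear forms on $A(\bar\Q)\otimes\Q$ whose $L$-linear extensions embed $\mathcal Y$ in $L^{2d}$. They embed $\mathcal Y\cap(A(\bar\Q)\otimes U)$ in $U^{2d}$. So the left side of the inequality in Theorem \ref{wald} is always at least $2d/g$.

We have $\Lie(B)\otimes\C=\bigoplus_\iota\Lie(A)\otimes\C$. If the lemma were false, we could take $\nu=(d-1)[L:\Q]$. This gives $d/g\le(d-1)/(g-d+1)$, that is, $g\le d(d-1)$.
\end{proof}

\section{Finite generation}

\begin{proof}[Proof of Theorem \ref{artin}]
Let $F$ be the Galois field cut out by $\rho$, and put $G=\Gal(F_n/\Q)$. Suppose that $W=\rho\otimes\chi$ occurs, where $\chi$ has conductor $p^n$ and $n$ is large. We realize $W$ over a number field $L$. The dual $W^*$ also occurs, because $A(F_n)\otimes\Q$ is a rational representation. A generator of $\Gal(F_n/F_{n-1})$ acts on $W$ by a non-trivial $p$-th root of unity. So $W\not\cong W^*$, and both occur among the points of trace zero.

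For a representation $W'$ of $G$ over $\C$, let $r(W')$ be the largest rank of $\log\circ\,x$, as $x$ runs over the $G$-maps $W'\to A(F_n)\otimes\C$. An element $\tau\in\Gal(\bar\Q_p/\Q_p)$ commutes with $\log$, and it acts on $A(F_n)$ through $G$. Hence $r(W'^\tau)=r(W')$.

By assumption (2), complex conjugation lies in the decomposition group at $p$ of $\Q(\rho,\mu_p)$. The same is true for $\Q(\rho,\mu_{p^n})$, an abelian field of odd degree over it. So for each embedding $\iota:L\to\C$ we have
\begin{equation}\label{ranks}
r(\iota W)=r(\iota W^*).
\end{equation}

Choose non-zero $G$-maps $x:W\to A(F_n)\otimes L$ and $y:W^*\to A(F_n)\otimes L$ which attain these largest ranks for every $\iota$. This is possible, since we need only avoid finitely many proper subvarieties. The space $\mathcal Y=x(W)\oplus y(W^*)$ has dimension $2d$.

Fix $\iota$, and extend scalars to $\C$. A differential $\omega$ gives vectors $a_\omega=\log_\omega\circ\,x\in W^*$ and $b_\omega=\log_\omega\circ\,y\in W$. Let $\mathcal R\subset W^*\oplus W$ be the space of all pairs $(a_\omega,b_\omega)$. Its dimension equals that of the span of the logarithms of $\mathcal Y$.

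We apply \eqref{trace}, extended bilinearly, to $x(w)$ and $y(w^*)$. Schur orthogonality gives
\[
0=\sum_{\sigma\in G}a_\omega(\sigma w)\,(\sigma w^*)(b_\omega)=\frac{|G|}d\,a_\omega(b_\omega)\,w^*(w).
\]
So $\mathcal R$ is totally isotropic for the split quadratic form $a(b)$, and $\dim\mathcal R\le d$.

Suppose that $\dim\mathcal R=d$. Since $d$ is odd, the complementary maximal isotropic subspaces $W$ and $W^*$ belong to different families. Hence $\dim(\mathcal R\cap W)$ and $\dim(\mathcal R\cap W^*)$ have different parities. But these dimensions are $d-r(\iota W)$ and $d-r(\iota W^*)$, which are equal by \eqref{ranks}.

Thus $\dim\mathcal R\le d-1$ for every $\iota$. This contradicts Lemma \ref{coefficients}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to show that the rank of $A(F_n)$ is eventually constant. Indeed, the torsion subgroup of $A(F_\infty)$ is finite \cite{Ribet}. Multiplication by its order then maps $A(F_\infty)$ into some $A(F_n)$, with finite kernel.

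In case (1), the irreducible characters of $\Gal(F/\Q)$ have odd degree and take values in $\Q(\mu_{p^\infty})$. So Theorem \ref{artin} applies to all of them.

In cases (2) and (3), the permutation representation of $F$ is $1\oplus\rho$, where $\rho$ is absolutely irreducible of degree $d=m-1$ and has rational character. Theorem \ref{artin} applies to the trivial representation. In case (2) it applies to $\rho$ as well, and we are done.

It remains to treat $\rho$ in case (3), where $d$ is even. Here $F$ is not Galois and has no proper subfield other than $\Q$, so $F_n=F\otimes\Q_n$. Suppose that, for a large $n$, there is a point $P\in A(F_n)$ of infinite order with trace zero both to $F_{n-1}$ and to $\Q_n$.

Let $U\subset F\otimes\Q_p$ be the kernel of the trace to $\Q_p$. Its trace form has rank $d$, and its determinant is $m\,d_F$ modulo squares. Let $\mathcal N\subset\Q_n\otimes\Q_p$ be the kernel of the trace to $\Q_{n-1}\otimes\Q_p$. The algebra $\Q_p[\Gal(\Q_n/\Q)]$ acts on $\mathcal N$ through a field $E\cong\Q_p(\zeta_{n-1})$, and $\mathcal N$ is a line over $E$. Let $E^+$ be the subfield fixed by inversion of the group elements.

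The trace form on $U\otimes\mathcal N$ equals $\Tr_{E/\Q_p}\circ H$, for a unique form $H$ which is Hermitian with respect to $E/E^+$. The form $H$ is the tensor product of the trace form of $U$ with a Hermitian form of rank one. Since $d$ is even, $\det H$ equals $m\,d_F$ modulo norms.

By local class field theory, an element $b\in\Q_p^\times$ is a norm from $E$ to $E^+$ if and only if $b^{[E^+:\Q_p]}$ is a norm from $E$ to $\Q_p$. This holds if and only if the unit part of $b$ is a square modulo $p$. So by our assumption $(-1)^{d/2}\det H$ is not a norm, and $H$ is not hyperbolic. By Jacobson's theorem \cite{Jacobson}, the quadratic form $H(z,z)$ over $E^+$, of rank $2d$, is not hyperbolic either.

For $\omega$ defined over $\Q_p$ we have $\log_\omega P\in U\otimes\mathcal N$. We apply \eqref{trace} to $P$ and all its conjugates over $F$. This gives $H(\log_\omega P,\log_\omega P)=0$ for all $\omega$. After polarizing in $\omega$, we see that the $E^+$-span $\mathcal R$ of the $\log_\omega P$ is totally isotropic. Hence $\dim_{E^+}\mathcal R\le d-1$.

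Let $\chi$ be a faithful character of $\Gal(\Q_n/\Q)$, with values in $L=\Q(\zeta_{n-1})$. Let $P_\chi$ and $P_{\chi^{-1}}$ be the corresponding components of $P$. Their Galois conjugates span copies of $\rho\otimes\chi$ and $\rho\otimes\chi^{-1}$, and hence a space $\mathcal Y$ of dimension $2d$. For each $\iota$, the space $\mathcal R\otimes_{E^+,\iota}\C$ is the space of pairs of functions
\[
\big(\sigma\mapsto\log_\omega(\sigma P_\chi),\ \ \sigma\mapsto\log_\omega(\sigma P_{\chi^{-1}})\big).
\]
So the logarithms of $\mathcal Y$ span at most $d-1$ dimensions. This again contradicts Lemma \ref{coefficients}.
\end{proof}

\textbf{The remaining representations:} We end with a question. For an arbitrary irreducible $\rho$ of degree $d$, the first proof above still gives $\dim\mathcal R\le d$. So unbounded growth of the rank would produce a space $\mathcal Y$ of dimension $2d$ whose logarithms span at most $d$ dimensions, under every embedding of the coefficients. Can this happen when $g>d$? For large $g$ it is exactly the limiting case of Theorem \ref{wald}, an abelian analogue of the four exponentials problem. A negative answer would remove the conditions on the parity and on the character field from Theorem \ref{artin}.

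\section{Appendix}

We show that the hypothesis of large monodromy is often satisfied.

\begin{proposition}
Let $\ell=2g+1\ge11$ be prime, and let $p$ be an odd prime which is a primitive root modulo $\ell$. Consider the monic polynomials $f\in\Z[x]$ of degree $\ell$ with $f\equiv x^\ell+1\bmod p$. For a subset of density one, the Jacobian of $y^2=f(x)$ has large monodromy at $p$.
\end{proposition}

\begin{proof}
Let $M$ be the first crystalline cohomology of the common reduction, over $\Q_p$, with Frobenius $\Phi$. The action of $\mu_\ell$ splits $M$ into lines $M_a$, for $a\in(\Z/\ell)^\times$. The operator $\Phi$ permutes these lines cyclically, and $\Phi^gM_a=M_{-a}$. So $\Phi$ has distinct eigenvalues, all of slope $1/2$.

Let $\Lambda$ be a Lagrangian complementary to $\Phi^g\Lambda$. Let $\nu_\Lambda$ be the cocharacter of $\Sp(M)$ with weight $1$ on $\Lambda$ and weight $-1$ on $\Phi^g\Lambda$. Let $H_\Lambda$ be the connected group generated by its conjugates under the powers of $\Phi$.

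\emph{Step 1: $H_\Lambda=\Sp(M)$ for general $\Lambda$.} We work over $\bar\Q_p$. For $\Lambda=M_1\oplus\dots\oplus M_g$, the derivatives of these cocharacters span a Cartan subalgebra. This is because $\sum_{a=1}^g\eta(a)=(\bar\eta(2)-2)B_{1,\eta}\ne0$ for each odd character $\eta$ modulo $\ell$. Dominance of the characteristic polynomial map on their span is an open condition. So $H_\Lambda$ has rank $g$ for general $\Lambda$.

A subspace stable under $H_\Lambda$ and $\Phi$ meets $\Lambda$ in half its dimension, and so does its orthogonal complement. There are only finitely many $\Phi$-stable subspaces, and a general Lagrangian meets a given subspace of dimension at most $g$ trivially. So $H_\Lambda$ and $\Phi$ together act irreducibly.

By Clifford's theorem $H_\Lambda$ is reductive, and $M$ is a sum of $k$ irreducible $H_\Lambda$-modules which $\Phi$ permutes transitively. As $H_\Lambda$ has maximal rank, it is $\Sp_{2g/k}^k$ or $\mathrm{GL}_{2g/k}^{k/2}$.

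Suppose that $k\ge2$. The Lagrangians defined by cocharacters of one such subgroup form a set of dimension at most $g^2/4+g/2$. The conjugates of the subgroup that are normalized by the semisimple element $\Phi$ form finitely many orbits under its centralizer, a torus of dimension $g$. For $g\ge5$ we have $g^2/4+3g/2<g(g+1)/2$. So $k=1$ for general $\Lambda$.

\emph{Step 2: the Galois representation.} Suppose that the Hodge filtration $\Lambda$ of the curve satisfies $H_\Lambda=\Sp(M)$. Let $W$ be its first $p$-adic \'etale cohomology, and let $\mathbf I$ be the Zariski closure of inertia. By Chevalley's theorem, $\mathbb G_m\mathbf I$ is the stabilizer of a line in a sum of copies of some $W^{\otimes i}$.

The corresponding line in crystalline cohomology over $\breve\Q_p$ is stable under Frobenius and has slope $i/2$. By admissibility it lies in $\Fil^{i/2}$. Applying Frobenius, we see that it lies in the same step of the filtration defined by each $\Phi^k\Lambda$. So it is fixed by all the conjugates of $\nu_\Lambda$, and hence by $\Sp(M)$.

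The invariant tensors are built from the symplectic pairing, so the original line is fixed by $\Sp(W)$. Thus $\mathbf I\supset\Sp(W)$. The Lie algebra of the image of inertia contains the derived algebra of $\Lie\mathbf I$. So the monodromy is large.

\emph{Step 3: density.} The map $f\mapsto\Lambda$ is analytic on the $p$-adic polydisc $f\equiv x^\ell+1$. The complex monodromy of the hyperelliptic family is Zariski dense in the symplectic group \cite{ACampo}. By \cite[Lemma 3.3]{LV}, the image of the polydisc is therefore Zariski dense in the Lagrangian Grassmannian. So the exceptional $f$ lie in the zero set of a non-zero analytic function. This set is closed and has measure zero, and hence its integral points have density zero.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACampo} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979).
\bibitem{Berger} L. Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles}, Invent. Math. 148 (2002).
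\bibitem{Berger2} L. Berger, \emph{Repr\'esentations de de Rham et normes universelles}, Bull. Soc. Math. France 133 (2005).
\bibitem{BK} S. Bloch, K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem{Bouganis} T. Bouganis, \emph{Non-abelian congruences between special values of $L$-functions of elliptic curves; the CM case}, Int. J. Number Theory 7 (2011).
\bibitem{CC1} F. Cherbonnier, P. Colmez, \emph{Repr\'esentations $p$-adiques surconvergentes}, Invent. Math. 133 (1998).
\bibitem{CC2} F. Cherbonnier, P. Colmez, \emph{Th\'eorie d'Iwasawa des repr\'esentations $p$-adiques d'un corps local}, J. Amer. Math. Soc. 12 (1999).
\bibitem{CFKSV} J. Coates, T. Fukaya, K. Kato, R. Sujatha, O. Venjakob, \emph{The $GL_2$ main conjecture for elliptic curves without complex multiplication}, Publ. Math. IH\'ES 101 (2005).
\bibitem{Colmez} P. Colmez, \emph{$(\varphi,\Gamma)$-modules et repr\'esentations du mirabolique de $GL_2(\Q_p)$}, Ast\'erisque 330 (2010).
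\bibitem{FM} B. Forr\'as, K. M\"uller, \emph{On the cohomology of plus/minus Selmer groups of supersingular elliptic curves in weakly ramified base fields}, arXiv:2407.08430.
\bibitem{GZ} H. Geng, S. Zhai, \emph{On Greenberg's conjecture for elliptic curves}, arXiv:2612.29268.
\bibitem{HM} Y. Hachimori, K. Matsuno, \emph{An analogue of Kida's formula for the Selmer groups of elliptic curves}, J. Algebraic Geom. 8 (1999).
\bibitem{IK} B.-H. Im, B. D. Kim, \emph{Ranks of rational points of the Jacobian varieties of hyperelliptic curves}, arXiv:1702.07837.
\bibitem{Jacobson} N. Jacobson, \emph{A note on hermitian forms}, Bull. Amer. Math. Soc. 46 (1940).
\bibitem{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque 295 (2004).
\bibitem{KPX} K. Kedlaya, J. Pottharst, L. Xiao, \emph{Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules}, J. Amer. Math. Soc. 27 (2014).
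\bibitem{LV} B. Lawrence, A. Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).
\bibitem{LP} A. Lei, G. Ponsinet, \emph{On the Mordell--Weil ranks of supersingular abelian varieties in cyclotomic extensions}, arXiv:1807.07604.
\bibitem{Mazur} B. Mazur, \emph{Rational points of abelian varieties with values in towers of number fields}, Invent. Math. 18 (1972).
\bibitem{Nakamura} K. Nakamura, \emph{Iwasawa theory of de Rham $(\varphi,\Gamma)$-modules over the Robba ring}, J. Inst. Math. Jussieu 13 (2014).
\bibitem{Ribet} K. Ribet, \emph{Torsion points of abelian varieties in cyclotomic extensions}, Enseign. Math. 27 (1981).
\bibitem{RJ} J. Rodrigues Jacinto, \emph{$(\varphi,\Gamma)$-modules de de Rham et fonctions $L$ $p$-adiques}, Algebra Number Theory 12 (2018).
\bibitem{Rohrlich} D. Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. 75 (1984).
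\bibitem{W1} M. Waldschmidt, \emph{On the transcendence method of Gel'fond and Schneider in several variables}, New Advances in Transcendence Theory, Cambridge Univ. Press, 1988.
\bibitem{W2} M. Waldschmidt, \emph{On the $p$-adic closure of a subgroup of rational points on an Abelian variety}, Afrika Mat. 22 (2011).
\end{thebibliography}

\end{document}
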